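# Wadge's lemma for projective sets implies projective determinacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that projective determinacy is equivalent to the semilinear ordering principle for projective sets: for all projective $A,B$, either $A\le_W B$ or $B\le_W \mathbb R\setminus A$. Harrington and Hjorth had derived determinacy from this principle at the first two levels of the projective hierarchy. We show that Wadge's lemma keeps every stage of the inductive definition of the core model at one fixed projective level, which contradicts weak covering.

## 1. Introduction

Does projective determinacy (PD) follow from the structure theory it imposes on the projective sets? The twelfth Delfino problem, due to Woodin, asked this for the conjunction of Lebesgue measurability, the Baire property and projective uniformization. Steel showed that the answer is no (see [CL]). Hauser and Schindler [HS] and Schindler [Sc] showed that this conjunction has only the strength of infinitely many suitably strong cardinals.

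We give a positive answer for another basic consequence of determinacy, Wadge's lemma. Let $\mathbb R=\omega^\omega$, and write $A\le_W B$ if $A$ is a continuous preimage of $B$. The *semilinear ordering principle* (SLO) for a class of sets says that any $A,B$ in the class satisfy $A\le_W B$ or $B\le_W\mathbb R\setminus A$.

Solovay conjectured that SLO for all sets implies AD in $L(\mathbb R)$; see [AL] for background. The best previous results known to me are the following.

- Harrington [Ha] proved that SLO for $\Pi^1_1$ sets implies $\Pi^1_1$ determinacy.
- Hjorth [Hj], using Steel's work on the $\Sigma^1_3$ correctness of $K$, proved that SLO for $\Pi^1_2$ sets implies $\Pi^1_2$ determinacy.

**Theorem (ZFC).** *The following are equivalent.*

1. *PD.*
2. *Every Wadge game between two projective sets is determined.*
3. *SLO holds for the projective sets.*
4. *For every $j\ge1$ and every projective $X\notin\Sigma^1_j$, every $\Pi^1_j$ set is Wadge reducible to $X$.*

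The implications $1\Rightarrow2\Rightarrow3\Rightarrow4$ are classical. We prove $4\Rightarrow1$. The theorem also holds in ZF+DC, since one can force choice over $L(\mathbb R)$ without adding reals. In particular, ZF+DC+SLO implies that $M_n^\#(x)$ exists for every $n$ and every real $x$.

We do not settle Solovay's conjecture for all of $L(\mathbb R)$, and the equivalence is not level by level. Nor do we settle the two variants of the Delfino problem at the end of [Sc]; see [HM] for recent related work.

**Outline.** Suppose determinacy first fails at some projective level. Then $K$ exists in sufficiently closed inner models. Steel's inductive definition of $K$ uses the sets of $\beta$-strong premice, and each stage adds a real quantifier. The main new point is that any two $\beta$-strong premice are comparable, in the sense that there is a certificate that one is $\beta$-strong if the other is. A set with this property cannot be Wadge complete, so Wadge's lemma removes the new quantifier. Thus $K|\omega_1$ is projective, and this contradicts weak covering, as in [HS]. No higher analogue of $\Sigma^1_3$ correctness is needed.

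**Conventions.** Pointclasses are boldface unless a parameter is displayed. The complexity of a relation on hereditarily countable sets means its complexity in the codes. Premice are Mitchell–Steel premice, as in [St10]. Iteration trees are normal.

## 2. Results used

### Determinacy

**(D1)** If every non-Borel $\Sigma^1_1$ set is $\Sigma^1_1$-complete, then every real has a sharp, and so $\Pi^1_1$ determinacy holds [Ha].

**(D2)** $\Pi^1_{n+1}$ determinacy implies that $M_n^\#(a)$ exists and is $\omega_1$-iterable for every real $a$ [MSW], and hence for every countable transitive $a$. If $M_{n+1}^\#(z)$ exists and is $\omega_1$-iterable, then $\Pi^1_{n+2}(z)$ determinacy holds [Ne].

**(D3)** Let $k\ge2$ be even. Under $\Delta^1_{k-2}$ determinacy (no hypothesis if $k=2$), $\Sigma^1_k$ has the scale property. It therefore has uniformization and reduction, and some disjoint pair of $\Sigma^1_k$ sets is not separated by any $\Delta^1_k$ set [Mo, 4B, 6C]. Also, $\Delta^1_k$ determinacy implies $\Pi^1_k$ determinacy (Martin; see [KS]).

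Assume statement 4 of the theorem from now on, and call it **(H)**. By (D1), every real has a sharp. Suppose toward a contradiction that $\Pi^1_{n+1}$ determinacy holds and $\Pi^1_{n+2}$ determinacy fails, where $n\ge 0$. Let

$$k=\text{the even number in }\{n+2,\ n+3\}.$$

By (D3), $\Sigma^1_k$ has the scale property, and we can fix a real $z$ and an undetermined set in $\Pi^1_{n+2}(z)\cap\Delta^1_k(z)$. "Premouse" now means $z$-premouse.

### Q-structures

Let $R$ be a passive premouse of limit height $\delta$. A *Q-structure for $R$* is a $\delta$-sound premouse $Q\trianglerighteq R$ such that:

- $\delta$ is a strong cutpoint of $Q$, and $Q$ is $n$-small and iterable above $\delta$;
- $\delta$ is Woodin in $Q$, if $\delta\in Q$;
- $Q$ projects below $\delta$ or defines a failure of the Woodinness of $\delta$.

Construed as a premouse over $R$, such a $Q$ is a level of $M_n(R)$, so it is unique.

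**(Q1)** For countable $R$, the relation "$Q$ is the Q-structure for $R$" is $\Sigma^1_k(z)$. This is Steel's computation of iterability [St95]. For even $n$ it is the computation giving the $\Sigma^1_{n+2}$-good wellorder of the reals of $M_n$. For odd $n$ it follows from the uniform $\Pi^1_{n+2}$ definition of $M_n^\#$.

**(Q2)** Suppose $\mathcal T$ has limit length and $Q$ is the Q-structure for its common part model $M(\mathcal T)$. Then at most one cofinal branch $b$ has $Q$ as an initial segment of the wellfounded part of $M_b^{\mathcal T}$ [St10, §6].

### The core model

We use the $K$ existence dichotomy and the theory of [St96] in their standard form relative to $M_n^\#$; see [St02], [St05] and [SS]. Suppose $\Omega$ is measurable and $M_n^\#(a)$ exists and is $(\Omega+1)$-iterable for all $a\in V_\Omega$. Then either $M_{n+1}^\#(z)$ exists and is $(\Omega+1)$-iterable, or $K=K(z)$ exists and the following hold.

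**(K1)** $K$ is unchanged by forcing in $V_\Omega$, and $\alpha^{+K}=\alpha^+$ for measure one many $\alpha<\Omega$.

**(K2)** For each $\gamma<\Omega$ there is a *soundness witness* $W\trianglerighteq K|\gamma$. This is an $(n+1)$-small weasel without Woodin cardinals in which $\Omega$ is thick, and which has the hull and definability properties at every $\mu<\gamma$. It has a unique $(\Omega+1)$-strategy, and its iterates are iterable.

**(K3)** Consider a successful coiteration in which each side starts from $W$ or from a phalanx $(W,P,\beta)$ with $P\in V_\Omega$. One side *loses*: its main branch does not drop, and its last model has height at most $\Omega$ and is an initial segment of the other last model.

If the losing model lies above a set premouse, the coiteration has length less than $\Omega$. If it lies above $W$, so does the other last model. In that case neither main branch drops, the last models are equal, and the common fixed points of the two branch embeddings form a thick class. These are the comparison facts of [St96, §3], as used for phalanxes in [St96, §6].

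We also use condensation [St10, Theorem 5.1] and the embedding normalization of Schlutzenberg and Steel, recalled in Lemma 4.1.

## 3. Consequences of (H)

The first lemma abstracts Hjorth's observation that the mouse order is a norm on the wrong side of the hierarchy. Its proof follows Jockusch's proof that creative sets are not semirecursive.

**Lemma 3.1.** *Let $G\in\Pi^1_k$. Suppose $\preceq$ is a $\Sigma^1_k$ relation such that*

- *if $p,q\in G$, then $p\preceq q$ or $q\preceq p$;*
- *if $q\in G$ and $p\preceq q$, then $p\in G$.*

*Then $G\in\Sigma^1_k$.*

*Proof.* Suppose not, and let $A,B$ be disjoint $\Sigma^1_k$ sets. By (H) there are continuous $a,b$ with $x\notin A\iff a(x)\in G$ and $x\notin B\iff b(x)\in G$. Put

$$C=A\cup\{x: b(x)\preceq a(x)\},\qquad D=B\cup\{x:a(x)\preceq b(x)\}.$$

These $\Sigma^1_k$ sets cover $\mathbb R$. If $x\in B$, then $a(x)\in G$ and $b(x)\notin G$, so $x\notin C$. Similarly $A\cap D=\emptyset$. Reducing $(C,D)$ gives a $\Delta^1_k$ set separating $A$ from $B$. Since $A,B$ were arbitrary, this contradicts (D3). ∎

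**Lemma 3.2.** *Let $\Lambda$ be $\Pi^1_1$ or $\Sigma^1_k$, and let $X\subseteq\mathrm{WO}\times\mathbb R$ be projective. If $X_\xi=\{(w,p)\in X:|w|\le\xi\}$ is in $\Lambda$ for every $\xi<\omega_1$, then $X\in\Lambda$.*

*Proof.* Let $\check\Lambda$ be the dual class. Take $U'\subseteq\mathbb R^3$ in $\check\Lambda$ universal for $\check\Lambda$ subsets of $\mathbb R^2$, and let $U(e,y)\iff U'(e,e,y)$. Fix $C\in\check\Lambda\setminus\Lambda$.

If $X\notin\Lambda$, then (H) gives a continuous reduction $f=(f_0,f_1)$ of $U$ to $X$. By universality there is $e$ such that for all $y$,

$$U(e,y)\iff f_0(e,y)\notin\mathrm{WO}\ \text{ or }\ y\in C.$$

The first alternative never holds, since $U(e,y)$ implies $f(e,y)\in X$. Hence $\{f_0(e,y):y\in\mathbb R\}$ is an analytic subset of WO, and is bounded by some $\xi$. Then $y\in C\iff f(e,y)\in X_\xi$. So $C\in\Lambda$, a contradiction. ∎

**Lemma 3.3.** *Every projective subset of $\omega_1$ lies in $L[y]$ for some real $y$. Every set of reals with a projective wellorder is countable.*

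*Proof.* By Lemma 3.2, the set of codes of a projective $X\subseteq\omega_1$ is $\Pi^1_1(y)$ for some $y$. As in Solovay's argument under AD, $\xi\in X$ if and only if $\mathrm{Col}(\omega,\xi)$ forces over $L[y]$ that the generic code of $\xi$ satisfies this $\Pi^1_1(y)$ formula. So $X\in L[y]$.

The first $\omega_1$ elements of an uncountable projective wellorder of reals would give a projective subset of $\omega_1\times\omega$. Some $L[y]$ would then have uncountably many reals, although $y^\#$ exists. ∎

The next proof adapts the classical category argument for Suslin sets.

**Lemma 3.4.** *Every $\Sigma^1_k$ set has the Baire property.*

*Proof.* It suffices to show that each nonmeager $A\in\Sigma^1_k$ is comeager in some nonempty open set. Fix a $\Sigma^1_k$ scale $(\varphi_i)$ on $A$. The *nodes* of $x\in A$ are the pairs $(x{\restriction}i,\langle\varphi_j(x):j<i\rangle)$. Let $A_u$ be the set of $x\in A$ with node $u$.

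Define increasing countable families $\mathcal Z_\eta$ of closed nowhere dense sets, for $\eta<\omega_1$. Start with $\emptyset$ and take unions at limits. To form $\mathcal Z_{\eta+1}$, add every nowhere dense set of the form $\mathrm{cl}(A_u\setminus\bigcup\mathcal Z_\eta)$. Identify closed sets with their trees. The sets added are projectively wellordered by the least corresponding $u$, so there are countably many by Lemma 3.3.

Each initial segment of this recursion is coded by a real. Hence $\bigcup_\eta\mathcal Z_\eta$ also has a projective wellorder, and is countable. Choose $\eta$ with $\mathcal Z_{\eta+1}=\mathcal Z_\eta$ and put $Z=\bigcup\mathcal Z_\eta$. Whenever $A_u\setminus Z$ is nonempty, so is $O_u=\mathrm{int}\,\mathrm{cl}(A_u\setminus Z)$. In particular $O_\emptyset\neq\emptyset$.

Given a nonempty open $O\subseteq O_u$, take $x\in O\cap A_u\setminus Z$. A long enough node $v$ of $x$ properly extends $u$ and satisfies $\emptyset\neq O_v\subseteq O$. So in the Banach–Mazur game on $O_\emptyset$, the second player can force the outcome into $\bigcap_iO_{u_i}$ for a strictly increasing sequence of nodes $u_i$. The limit property of the scale puts the outcome in $A$. Hence $A$ is comeager in $O_\emptyset$. ∎

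**Lemma 3.5.** *Let $F$ be a projective function from bounded subsets of $\omega_1$ to bounded subsets of $\omega_1$. There is a transitive model of ZFC that is closed under $F$ and in which $\omega_1^V$ is measurable.*

*Proof.* Let $u=\sup_y(\omega_1^V)^{+L[y]}$, the second uniform indiscernible, and let $H=\bigcup_yL_u[y]$. Let $\mathcal C$ be the club filter on $\omega_1$, and put $\hat F=\{(a,\xi):\xi\in F(a)\}$.

Using sharps, the structure $(H,\in,\hat F,\mathcal C)$ has a projective interpretation in the reals. By Lemma 3.3, every subset of $\omega_1$ definable over it belongs to $H$. Every set has size at most $\omega_1$ in $H$, so this structure satisfies full separation. Also $\mathcal C$ measures every subset of $\omega_1$ in $H$.

By induction, $J_\xi[\hat F,\mathcal C]\in H$ for all $\xi<u$. Successor steps follow from separation. At a limit $\xi$, pull the structure back along its canonical surjection from finite sequences of ordinals below $\omega\xi$. The pullback is definable over $H$, so it and its transitive collapse belong to $H$. Thus $M=J_u[\hat F,\mathcal C]$ is a definable subclass of $H$.

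Let $B$ be the set of bounded subsets of $\omega_1$ in $M$. For $\gamma<\omega_1$, the set $\mathcal P(\gamma)\cap M$ is countable by Lemma 3.3. So $B$ has a definable enumeration of length $\omega_1$, and $B\in L_u[y]$ for some $y$.

Let $X\in\mathcal P(\omega_1)\cap M$. Choose $y'\ge_Ty$ with $X\in L[y']$, and an elementary $j:L[y']\to L[y']$ with critical point $\omega_1^V$. All proper initial segments of $X$ lie in $L[y]$, so the same holds for $j(X)$. Hence $X=j(X)\cap\omega_1\in L[y]$.

It follows that $M=J_u[A,U]$, where $A=\hat F\cap(B\times\omega_1)$ and $U=\mathcal C\cap L[y]$. Both $A$ and $U$ belong to $H$, hence to some $L_u[y'']$, which is a model of ZFC. Therefore $M\models\mathrm{ZFC}$. It is closed under $F$, and $U\cap M$ is a normal measure on $\omega_1^V$ in $M$. ∎

Put $\Omega=\omega_1^V$. Call a transitive model $N$ of ZFC *suitable* if:

- $z\in N$ and $\Omega$ is measurable in $N$;
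- $V_\Omega^N$ is closed under $a\mapsto M_n^\#(a)$;
- $N$ is $\Sigma^1_k$-correct.

Such an $N$ sees that these mice are $(\Omega+1)$-iterable, since it contains the Q-structures guiding their strategies and $\Omega$ is measurable in $N$. It also computes Q-structures correctly.

**Lemma 3.6.** *Every real belongs to a suitable $M$ such that, for each infinite $\alpha<\Omega$, some $\mathrm{Col}(\omega,\alpha)$-generic extension of $M$ is suitable.*

*Proof.* Uniformize a universal $\Pi^1_{k-1}$ relation by a $\Sigma^1_k$ function, and extend it by a constant to a total function $f$. A transitive model of ZFC closed under $f$ is $\Sigma^1_k$-correct.

Let $\tau$ be a nice $\mathrm{Col}(\omega,\alpha)$-name for a real, with $\alpha<\omega_1$. By Lemma 3.4, $g\mapsto f(\tau_g)$ is Baire measurable on $\alpha^\omega$. Let $\tau^f$ be the name in which $p$ assigns value $i$ to $m$ exactly when $f(\tau_g)(m)=i$ for comeager many $g\supseteq p$. Then $(\tau^f)_g=f(\tau_g)$ for comeager many $g$. The map $(\alpha,\tau)\mapsto\tau^f$ is projective.

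Apply Lemma 3.5 to a function coding this map, the operator $M_n^\#$, and constant functions for $z$ and the given real. The resulting $M$ is closed under $f$, as one sees from check names, so it is suitable.

For fixed $\alpha<\Omega$, the model $M$ has only countably many nice names for reals and countably many dense sets. Hence comeager many $g$ are generic over $M$ and make $M[g]$ closed under $f$. Small forcing preserves both the measurability of $\Omega$ and closure under $M_n^\#$. ∎

**In every suitable $N$, the core model $K^N$ exists.** Otherwise $N$ has $M_{n+1}^\#(z)$, and by (D2) it has a winning strategy for our undetermined set. That set is $\Delta^1_k(z)$, so being a winning strategy is a $\Pi^1_k(z)$ property. The strategy would then win in $V$.

## 4. Comparability of strong premice

Call a premouse *plain* if it is passive, $(n+1)$-small, and satisfies ZFC$^-$ + "there is a largest cardinal" + "there is no Woodin cardinal". A plain $P$ is *based on* $R$ if $R=P|\beta$ for an infinite cardinal $\beta$ of $P$. For $\beta=\omega$, $P|\beta$ means the base of the hierarchy. Write

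$$P\to_\beta M$$

if there is an elementary embedding of $P$ into an initial segment of $M$ that is the identity on $\beta$.

Let $P_0,P$ be based on the same $R$, of height $\beta$. A tree on the phalanx $(P_0,P,\beta)$ starts with the model $P$ and uses extenders of length greater than $\beta$. It applies those with critical point below $\beta$ to $P_0$.

A tree $\mathcal T$ is *guided* if, for each limit $\lambda<\mathrm{lh}(\mathcal T)$, the Q-structure for $M(\mathcal T{\restriction}\lambda)$ exists and is an initial segment of $M^{\mathcal T}_\lambda$. A guided tree is *bad* if either

1. it has a last model and an illfounded one-step normal extension; or
2. it has limit length, $M(\mathcal T)$ has a Q-structure $Q$, and no cofinal wellfounded branch $b$ has $Q\trianglelefteq M_b^{\mathcal T}$.

A countable phalanx is *weakly iterable* if it has no countable bad tree.

By (Q1), being guided is $\Sigma^1_k$. By (Q2), the last clause of 2 says that either no branch has $Q$ as an initial segment, or an illfounded one does. This is $\Sigma^1_2$ in $\mathcal T$ and $Q$. Hence **weak iterability is $\Pi^1_k$**.

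For the rest of this section, work in a suitable $N$. Fix a soundness witness $W=W^N$ for $K|\omega_2$, with strategy $\Sigma$. Let $\beta<\omega_1$ be an infinite cardinal of $W$.

Following Steel [St96, §6], a plain $P\in V_\Omega$ based on $W|\beta$ is *$\beta$-strong* if $P\to_\beta M$ for some $M$ of the following kind: $M$ is the last model of a tree on $W$ by $\Sigma$, of length less than $\Omega$, all of whose extenders have length greater than $\beta$. Such a $P$ is also $\mu$-strong for each infinite cardinal $\mu<\beta$ of $W$.

A *$\beta$-hull* is the transitive collapse of a countable $X\prec W|\theta$ with $\beta+1\subseteq X$, where $\theta>\omega_1$ is a successor cardinal of $W$. Every $\beta$-hull, and every such $W|\theta$, is $\beta$-strong.

**Lemma 4.1.** *Let $P$ be $\beta$-strong. Let $P_0$ be plain, based on $W|\beta$, and $\mu$-strong for every infinite cardinal $\mu<\beta$ of $W$. Let $\mathcal T$ be a guided tree on $(P_0,P,\beta)$ of length less than $\Omega$.*

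*(a) $\mathcal T$ is not bad. If it has limit length, then $M(\mathcal T)$ has a Q-structure.*

*(b) Suppose $\mathcal T$ has last model $M$. If $P'$ is plain, based on $W|\beta$, and $P'\to_\beta M$, then $P'$ is $\beta$-strong.*

Part (a) is essentially one direction of Steel's inductive characterization of $\beta$-strength. We use normalization in order to obtain (b) as well.

*Proof.* Let $\mathcal U$ and $\sigma_0$ witness that $P$ is $\beta$-strong. For each $\mu$, let $\mathcal U_\mu$ and $\pi_\mu:P_0\to Q_\mu$ witness that $P_0$ is $\mu$-strong.

We convert $\mathcal T$ into trees on $W$ by embedding normalization. This is the construction for a stack of two normal trees in [Sz], where it is called normal realization; see also [St22, Chapter 6]. It applies because a unique strategy has strong hull condensation. The conventions needed for Mitchell–Steel indexing are those of [Sz]. We recall the construction and check the one additional case.

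Let $M_0=P,M_1,\dots$ be the models of $\mathcal T$ and $E_\gamma$ its extenders. The construction produces trees $\mathcal W_\gamma$ by $\Sigma$, with $\mathcal W_0=\mathcal U$. It also produces copy maps $\sigma_\gamma$ from $M_\gamma$ into an initial segment of the last model of $\mathcal W_\gamma$. Put $F_\gamma=\sigma_\gamma(E_\gamma)$, and let $a_\gamma$ index the first model of $\mathcal W_\gamma$ with $F_\gamma$ on its sequence. For $\gamma<\gamma'$ the construction maintains:

> $(*)$ $\mathcal W_{\gamma'}$ extends $\mathcal W_\gamma{\restriction}(a_\gamma+1)^\frown\langle F_\gamma\rangle$, and $\sigma_{\gamma'}$ agrees with $\sigma_\gamma$ below $\mathrm{lh}(E_\gamma)$.

It also maintains commuting tree embeddings along the branches of $\mathcal T$.

The successor step uses the operation $W(\mathcal V,\mathcal W_\gamma,F_\gamma)$. Let $d$ index the model of $\mathcal W_\gamma$ to which normality applies $F_\gamma$. The input $\mathcal V$ is a tree by $\Sigma$ that agrees with $\mathcal W_\gamma$ through model $d$, and whose next extender $E$, if any, has $\mathrm{crit}(F_\gamma)<\nu(E)$. The output is the tree by $\Sigma$ consisting of $\mathcal W_\gamma{\restriction}(a_\gamma+1)$, then $F_\gamma$, then a copy of $\mathcal V$ from $d$ onward. In the absence of a drop, $\mathrm{Ult}(M^{\mathcal V}_\infty,F_\gamma)$ embeds into its last model by a map that is the identity below $\mathrm{lh}(F_\gamma)$.

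If $E_\gamma$ is applied to $M_\eta$, one takes $\mathcal V=\mathcal W_\eta$. This case, including its treatment of drops, is unchanged.

*The additional case* is that $\mu=\mathrm{crit}(E_\gamma)<\beta$, so that $E_\gamma$ is applied to $P_0$. By $(*)$, $\sigma_\gamma$ is the identity on $W|\beta$, and all extenders of $\mathcal W_\gamma$ have length greater than $\beta$. Hence $\mathrm{crit}(F_\gamma)=\mu$ and $d=0$.

Each $X\in\mathcal P(\mu)\cap W$ belongs to $P_0$ and equals $\pi_\mu(X)\cap\mu$. So it belongs to the last model of $\mathcal U_\mu$. The first extender $E$ of $\mathcal U_\mu$, if any, therefore has $\mathrm{lh}(E)>\mu^{+W}$ and $\nu(E)>\mu$. Thus $\mathcal U_\mu$ is a legitimate input, and there is no drop. Set

$$\mathcal W_{\gamma+1}=W(\mathcal U_\mu,\mathcal W_\gamma,F_\gamma).$$

Define a map from $\mathrm{Ult}(P_0,E_\gamma)$ to the image of $Q_\mu$ under the ultrapower by $F_\gamma$, by

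$$[a,f]\longmapsto\big[\sigma_\gamma(a),\ \pi_\mu(f){\restriction}[\mu]^{|a|}\big].$$

It is elementary by Łoś's theorem, because $\sigma_\gamma(X)=X=\pi_\mu(X)\cap[\mu]^{|a|}$ for all $X\subseteq[\mu]^{|a|}$ in $P_0$. It agrees with $\sigma_\gamma$ below $\mathrm{lh}(E_\gamma)$, because those ordinals are represented by functions into $\mu$, for which $\pi_\mu(f){\restriction}[\mu]^{|a|}=f$. Compose it with the embedding into the last model of $\mathcal W_{\gamma+1}$ to obtain $\sigma_{\gamma+1}$. This preserves $(*)$.

At a limit stage, $\Sigma$ chooses a cofinal branch of $\bigcup_\gamma\mathcal W_\gamma{\restriction}(a_\gamma+1)$. The construction projects it to a branch $b$ of $\mathcal T$, by sending a node $e$ to the least $\gamma$ with $e\le a_\gamma$. It then takes the direct limit along $b$.

This projection still preserves the tree order on nonzero nodes. Indeed, in the additional case, the predecessors of a node beyond $a_\gamma$ are $0$ and other nodes beyond $a_\gamma$. Moreover, the additional case occurs only at the first step of a branch of $\mathcal T$. So the limit step is unchanged.

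We obtain a strategy for the phalanx, all of whose models embed into initial segments of $\Sigma$-iterates of $W$. Let $b$ be a branch it chooses, and let $\delta$ be the height of the common part. If $b$ does not drop, then $M_b$ is plain, so $\delta\in M_b$ and $\delta$ is not Woodin there. If $b$ drops, then $M_b$ is $\delta$-sound and projects below $\delta$.

In either case some least initial segment of $M_b$ projects below $\delta$ or defines a failure of its Woodinness. This segment is iterable. By $(n+1)$-smallness, it has $\delta$ as a strong cutpoint and is $n$-small above $\delta$. So it is the Q-structure for the common part. By (Q2), every guided tree follows our strategy. This proves (a).

For (b), compose the given embedding of $P'$ with the last copy map. Copy maps are fully elementary on plain initial segments. By $(*)$, the composite is the identity on $\beta$, and the last $\mathcal W_\gamma$ uses only extenders of length greater than $\beta$. ∎

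**Lemma 4.2.** *Let $P,P'$ be countable, plain, and based on $W|\beta$.*

*(a) If $(P_0,P,\beta)$ is weakly iterable for every $\beta$-hull $P_0$, then $P$ is $\beta$-strong.*

*(b) Suppose $P$ and $P'$ are $\beta$-strong. Then, possibly after exchanging them, there are a $\beta$-hull $P_0$ and a countable guided tree on $(P_0,P,\beta)$ whose last model $M$ satisfies $P'\to_\beta M$.*

*Proof.* For (a), coiterate $(W,P,\beta)$ with $W$. For (b), coiterate $(W,P,\beta)$ with $(W,P',\beta)$. Use guided trees on the phalanxes. A tree of length less than $\Omega$ on $(W,P,\beta)$ can be regarded as a tree on $(W|\theta,P,\beta)$ for all large successor cardinals $\theta$ of $W$.

*The coiterations succeed.* At stage $\Omega$, measurability supplies the branches. Below $\Omega$, Lemma 4.1 handles (b).

In (a), the common part at a limit stage is an initial segment of the current model on the $W$ side. Let $\delta$ be its height. That model either has no Woodin cardinals, or is $\delta$-sound and projects below $\delta$. As in Lemma 4.1, it supplies the Q-structure. So a failure would give a bad tree on some $(W|\theta,P,\beta)$.

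Collapse a countable elementary submodel that contains this tree and includes $P\cup\{P\}$. We get a countable guided tree on $(P_0,P,\beta)$, where $P_0$ is a $\beta$-hull, since Q-structures collapse to Q-structures. The collapsed tree is still bad. To see this in case 2, note that a branch having the collapsed Q-structure as an initial segment is unique. By $\Sigma^1_1$ absoluteness and homogeneity of the collapse forcing, it would belong to the collapsed submodel, and so be illfounded. This contradicts the hypothesis of (a).

*The losing model does not lie above $W$.* Otherwise (K3) gives branch embeddings $i,i':W\to W^*$ with a thick class of common fixed points. One of them comes from a phalanx side, and so has critical point $\mu<\beta$. The definability property gives $i{\restriction}\beta=i'{\restriction}\beta$, so both have critical point $\mu$. The hull property then gives $i(X)=i'(X)$ for every $X\in\mathcal P(\mu)\cap W$. The first extenders on the two main branches are therefore compatible, which is impossible in a coiteration.

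So the losing model lies above $P$ or $P'$, and the coiteration has length less than $\Omega$. The losing branch embedding is elementary and is the identity on $\beta$.

In (a), this shows that $P$ is $\beta$-strong. In (b), say the $P'$ side loses. Then $P'\to_\beta M$, where $M$ is the last model of a guided tree on some $(W|\theta,P,\beta)$. Collapse a countable elementary submodel that contains this tree and embedding and includes $P\cup P'$. ∎

**Lemma 4.3.** *If $P$ is $\beta$-strong, $S\triangleleft P$ and $\rho_\omega(S)=\beta$, then $S\triangleleft W$.*

*Proof.* We may assume $\beta\in S$. Let $\mathcal U$, with last model $M$, and $\sigma$ witness that $P$ is $\beta$-strong. If $\sigma(\beta)=\beta$, then soundness gives $S=\sigma(S)\triangleleft M$. Otherwise $\sigma{\restriction}S$ has critical point $\beta$, and condensation gives $S\triangleleft M$, because $M|\beta$ is passive.

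If $\mathcal U$ is nontrivial, then $\mathrm{lh}(E_0^{\mathcal U})$ is a cardinal of $M$ above $\beta$, and $M$ agrees with $W$ below it. As $S$ projects to $\beta$, it lies below this cardinal. ∎

## 5. Proof of the theorem

Return to $V$. For $\xi<\omega_1$ we define a premouse $R_\xi$ of height $\beta_\xi$, and sets $T_\xi$ and $I_\xi$ of countable premice. Let $R_0$ be the base of the hierarchy, with $\beta_0=\omega$. At limits, let $R_\xi$ be the passive union of the earlier $R_\eta$. Put

$$T_\xi=\{P: P\text{ is countable, plain and based on }R_\xi,\text{ and }P\in I_\eta\text{ for all }\eta<\xi\},$$

$$I_\xi=\{P\in T_\xi:(P_0,P,\beta_\xi)\text{ is weakly iterable for all }P_0\in T_\xi\}.$$

Let $R_{\xi+1}$ be the passive union of all $S$ such that $\rho_\omega(S)=\beta_\xi$ and $S\triangleleft P$ for some $P\in I_\xi$.

Call a suitable $N$ *$\xi$-adequate* if $\langle R_\eta:\eta\le\xi\rangle\in\mathrm{HC}^N$ and $N$ contains a sequence of $\Sigma^1_k$ codes for $\langle I_\eta:\eta<\xi\rangle$.

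**Proposition 5.1.** *For each $\xi<\omega_1$, $R_\xi$ is a countable premouse, and the following hold.*

*(a) If $N$ is $\xi$-adequate, then $\beta_\xi$ is the $\xi$-th infinite cardinal of $W^N$, and $R_\xi=W^N|\beta_\xi$.*

*(b) If $N$ is $\xi$-adequate and $P\in\mathrm{HC}^N$, then $P\in I_\xi$ if and only if $N\models$ "$P$ is $\beta_\xi$-strong".*

*(c) $I_\xi$ is $\Delta^1_k$.*

*Proof.* We use induction on $\xi$. Once $R_\xi$ is known to be countable, Lemma 3.6 and (c) below $\xi$ show that every real belongs to a $\xi$-adequate model.

*Countability and (a).* Only the case $\xi=\eta+1$ needs an argument. Take two of the premice $S$ in the definition of $R_{\eta+1}$. They and their witnesses in $I_\eta$ are countable in some $\eta$-adequate model. By (b) at $\eta$ and Lemma 4.3, one is an initial segment of the other. So $R_{\eta+1}$ is a premouse with largest cardinal $\beta_\eta$. Its subsets of $\beta_\eta$ are projectively wellordered, so it is countable by Lemma 3.3.

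Let $N$ be $\xi$-adequate. If $S\triangleleft R_\xi$ projects to $\beta_\eta$, then $\Sigma^1_k$-correctness gives $P\in I_\eta\cap\mathrm{HC}^N$ with $S\triangleleft P$. Hence $S\triangleleft W^N$.

Conversely, suppose $S\triangleleft W^N$ projects to $\beta_\eta$. Then $S$ is countable in $N$, and is a proper initial segment of some $\beta_\eta$-hull. That hull belongs to $I_\eta$, so $S\triangleleft R_\xi$. This proves (a).

*(b).* Let $N$ be $\xi$-adequate. By (a) and the induction hypothesis, $T_\xi\cap\mathrm{HC}^N$ consists of the plain premice in $\mathrm{HC}^N$ that are based on $W^N|\beta_\xi$ and are $\mu$-strong in $N$ for every infinite $W^N$-cardinal $\mu<\beta_\xi$. In particular, it contains all $\beta_\xi$-hulls of $N$. So if $P\in I_\xi$, then Lemma 4.2(a) shows that $P$ is $\beta_\xi$-strong in $N$.

Conversely, let $P$ be $\beta_\xi$-strong in $N$. Then $P\in T_\xi$. By Lemma 4.1(a), $N$ satisfies

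$$\forall P_0\ \big(P_0\in T_\xi\Rightarrow(P_0,P,\beta_\xi)\text{ is weakly iterable}\big).$$

Since $N$ has a $\Sigma^1_k$ code for $T_\xi$, this is a $\Pi^1_k$ statement about a real of $N$. It therefore holds in $V$, and $P\in I_\xi$.

*(c).* The set $T_\xi$ is a countable intersection of $\Delta^1_k$ sets, so $I_\xi$ is $\Pi^1_k$. Define $P'\preceq P$ to mean:

> $P,P'\in T_\xi$, and for some $P_0\in T_\xi$ there is a countable guided tree on $(P_0,P,\beta_\xi)$ whose last model $M$ satisfies $P'\to_{\beta_\xi}M$.

This relation is $\Sigma^1_k$. We check the two hypotheses of Lemma 3.1.

Given $P,P'\in I_\xi$, take a $\xi$-adequate model in which both are countable. By (b) and Lemma 4.2(b), either $P\preceq P'$ or $P'\preceq P$.

Given $P\in I_\xi$ and $P'\preceq P$, take a $\xi$-adequate model in which $P$, $P'$ and the witnesses to $P'\preceq P$ are countable. There $P$ is $\beta_\xi$-strong, and $P_0$ is $\mu$-strong for all the relevant $\mu<\beta_\xi$. By Lemma 4.1(b), $P'$ is $\beta_\xi$-strong. By (b), $P'\in I_\xi$.

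Lemma 3.1 now shows that $I_\xi$ is $\Sigma^1_k$. ∎

**End of the proof.** By Proposition 5.1, each countable initial segment of the recursion is coded by a real, which lists codes for the $R_\eta$ and $\Sigma^1_k$ codes for the $I_\eta$. That such a real obeys the recursion is a single projective condition. Therefore the relations

- "$w\in\mathrm{WO}$ and $p$ codes a member of $I_{|w|}$",
- "$w\in\mathrm{WO}$ and $r$ codes $R_{|w|}$"

are projective. Their restrictions to $|w|\le\xi$ are $\Sigma^1_k$ for every $\xi<\omega_1$. By Lemma 3.2, both relations are $\Sigma^1_k(x)$ for a single real $x$.

Let $N$ be any suitable model containing $x$, and let $\xi<\omega_1^N$. The first relation gives $N$ a sequence of $\Sigma^1_k$ codes for $\langle I_\eta:\eta<\xi\rangle$. The second relation and $\Sigma^1_k$-correctness give $\langle R_\eta:\eta\le\xi\rangle\in\mathrm{HC}^N$. So $N$ is $\xi$-adequate. By Proposition 5.1(a), the $\xi$-th infinite cardinal of $K^N$ is countable in $N$. As $\xi$ was arbitrary, we have shown:

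> In every suitable $N$ containing $x$, the ordinal $\omega_1^N$ is a limit cardinal of $K^N$.

Now take $M\ni x$ as in Lemma 3.6. By (K1), choose an infinite cardinal $\alpha<\Omega$ of $M$ with $\alpha^{+K^M}=\alpha^{+M}$. Let $N$ be a suitable $\mathrm{Col}(\omega,\alpha)$-generic extension of $M$. Then $K^N=K^M$, so $\omega_1^N=\alpha^{+K^N}$ is a successor cardinal of $K^N$. This is a contradiction.

Thus, under (H), $\Pi^1_{n+1}$ determinacy implies $\Pi^1_{n+2}$ determinacy for every $n$. Together with (D1), this proves PD. ∎
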